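\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\QCoh}{\operatorname{D}_{\textnormal{qcoh}}}
\newcommand{\Coh}{\operatorname{D}_{\textnormal{coh}}^{\textnormal{b}}}
\newcommand{\Perf}{\operatorname{D}^{\textnormal{perf}}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
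\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sHom}{\mathcal{H}\!\mathit{om}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\op}{\mathrm{op}}

\title{Twice the embedding dimension suffices for strong generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, we show that the bounded derived category of any
nowhere dense closed subscheme of a smooth $n$-fold has Rouquier dimension
at most $2n-1$, and that this value is attained.
For such schemes this is the optimal quantitative form of
Aoki's strong generation theorem; it is new already for artinian rings.
The proof combines an Auslander algebra made of truncated complexes
with Goodwillie's theorem on relative $K$-theory.
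\end{abstract}

\maketitle

\section{Introduction}\label{s_intro}

A strong generator, in the sense of Bondal and Van~den~Bergh~\cite{BV},
builds every object of a triangulated category with a bounded number of cones.
The least possible bound is the dimension of the category,
defined by Rouquier~\cite{Rouquier}.

Extending theorems of Rouquier and Neeman~\cite{Neeman},
Aoki~\cite{Aoki} showed that $\dim\Coh(X)$ is finite whenever
$X$ is quasicompact, separated, quasiexcellent, and finite-dimensional;
see \cite{DLM} for versions for stacks.
His theorem does not say how large this number is.
It is at least $\dim X$ for affine~$X$~\cite{Mifune},
but it is unbounded already for artinian complete intersections~\cite{BIKO}.
The upper bounds for singular schemes in \cite{Rouquier,LO}
involve quantities such as Loewy lengths,
which are unbounded even among the subschemes of a fixed variety.

We find the best bound that depends only on an ambient smooth variety,
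in characteristic zero. The proof is given in Section~\ref{s_main}.

\begin{theorem*}
Let $k$ be a field of characteristic zero and $W$ a smooth separated
$k$-scheme of finite type and pure dimension~$n$.
Let $X\subset W$ be a nonempty, nowhere dense closed subscheme,
and let $c$ be the maximum of the projective dimensions
of the $\OO_{W,x}$-modules $\OO_{X,x}$. Then
\[
\dim\Coh(X)\leq n+c-1\leq 2n-1.
\]
For all $1\leq c\leq n$, the value $n+c-1$ is attained by
\[
X=\Spec k[x_1,\dots,x_n]/(x_1^{2c},\dots,x_c^{2c})\subset\mathbf{A}^n_k.
\]
\end{theorem*}

Nothing is assumed about the singularities or the nilpotents of~$X$.
For affine schemes the bound can be stated intrinsically.

\begin{corollary}\label{affine}
If $R$ is a finitely generated algebra over a field of characteristic zero,
then, with $\mm$ ranging over the maximal ideals,
\[
\dim\Coh(\Spec R)\leq
\max_{\mm}\,\max\{\dim R_\mm,\ 2\edim R_\mm-\depth R_\mm-1\}.
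\]
In particular, the largest value of $\dim\Coh(\Spec R)$ among artinian local
$\QQ$-algebras of embedding dimension $e\geq1$ is $2e-1$.
\end{corollary}

Our hypotheses are stronger than Aoki's.
We do not know whether the same bounds hold in positive or mixed characteristic,
or for arbitrary quasiexcellent $\QQ$-schemes.

Neeman and Aoki cover $X$ by a regular scheme,
and descent along the cover costs an uncontrolled number of cones.
We take an alteration $Y$ of a compactification of~$W$ instead, so that descent is free.
The pullback of $\OO_X$ is then a derived algebra with at most $c$ nonzero
homotopy sheaves, all living on a divisor;
the same phenomenon underlies the Brian\c{c}on--Skoda theorem of~\cite{MMRS}.
In Section~\ref{s_regular} we resolve this algebra by a noncommutative one
whose global dimension is locally at most $n+c$.
This adapts Auslander's construction~\cite{Auslander},
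which Kuznetsov and Lunts~\cite{KL} used to resolve nonreduced schemes.

It remains to turn this local bound into a global one, although $Y$ is not affine.
Olander~\cite{Olander} does so for regular schemes with an ample line bundle,
but with countably many generators.
We obtain a single generator in Section~\ref{s_connective} by lifting
the class that governs Serre duality to algebraic $K$-theory;
the comparison of Rouquier dimension with the amplitude of the Serre functor
goes back to Elagin and Lunts~\cite{EL}.
Section~\ref{s_nilpotent} saves the last cone,
and Section~\ref{s_optimal} shows that no more can be saved.

\subsection*{Convention}

Derived categories are treated as stable $\infty$-categories,
or as dg categories when they are linear over a field, and functors between them are derived.
Indexing is homological: a complex is $i$-connective if $\pi_j$ vanishes for $j<i$.
We write $\hom$ for mapping complexes and $\Hom$ for $\pi_0\hom$.
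Algebras may be derived, modules are right modules,
and Hochschild and cyclic homology are taken over~$\QQ$.

\section{Basic definitions}\label{s_def}

We fix the language of generation and of traces.

\begin{definition}
Let $G$ be an object of a stable $\infty$-category~$\cat{C}$.
Let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of~$G$,
and $\langle G\rangle_{r+1}$ of the summands of extensions of an object of
$\langle G\rangle_r$ by one of $\langle G\rangle_1$.
The \emph{dimension} $\dim\cat{C}$ is the least $d$ such that
$\cat{C}=\langle G\rangle_{d+1}$ for some~$G$.
A morphism is a \emph{$G$-ghost} if $\pi_*\hom(G,-)$ sends it to zero.
\end{definition}

\begin{remark}\label{ghost}
If $M\in\langle G\rangle_r$, every composite of $r$ $G$-ghosts with source~$M$ is zero;
this is the ghost lemma \cite[Lemma~4.11]{Rouquier}.
Conversely, suppose that $\cat{C}$ is linear over a field and
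$\pi_*\hom(G,M)$ is always finite-dimensional.
By repeatedly taking the cofiber of $\hom(G,M)\otimes G\to M$, we see that every $M$ is
the source of a composite of $r$ $G$-ghosts whose fiber lies in $\langle G\rangle_r$.
\end{remark}

Let $Y$ be a separated noetherian scheme and $\Lambda$ an associative algebra in $\QCoh(Y)$.
We use the following standard facts (cf.\ \cite{TT,BV,BFN}).
The category $\D(\Lambda)$ of $\Lambda$-modules in $\QCoh(Y)$ has a compact generator.
Its subcategory $\Perf(\Lambda)$ of compact objects consists of the locally perfect modules.
Localizing invariants of $\Perf(\Lambda|_U)$ satisfy Zariski descent in~$U$.
Bimodules over~$\Lambda$, which we always take in $\QCoh(Y)$, are the same as
$\QCoh(Y)$-linear colimit preserving endofunctors of $\D(\Lambda)$.
Accordingly we write $UM$ for the tensor product of a module~$M$ with a bimodule~$U$,
here and over dg categories.

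\begin{definition}\label{trace}
Let $\cat{C}$ be a small dg category over~$\QQ$ and $k$ a field containing~$\QQ$.
A \emph{$k$-finite module} is a $\cat{C}\otimes_\QQ k$-module whose values are
perfect over~$k$. Morphisms between such modules are understood to be $k$-linear.
Let $U$ be a $\cat{C}$-bimodule, $\gamma\in\HH_0(\cat{C},U)$,
and $\theta\colon UM\to M$ a $k$-linear morphism with $M$ $k$-finite.
We define $\tr_\gamma(\theta)$ to be the image of $\gamma$ under
\[
\HH_0(\cat{C},U)\xrightarrow{\theta}\HH_0(\cat{C},\End_k(M))
=\pi_0(M\otimes_{\cat{C}\otimes k}M^*)\xrightarrow{\mathrm{ev}}k.
\]
\end{definition}

This construction is compatible with restriction along functors and along maps of bimodules.
By the naturality of evaluation it is cyclic: for $k$-finite $M$ and $M'$,
\begin{equation}\label{cyclic}
\tr_\gamma(f\circ g)=\tr_\gamma(g\circ Uf)
\qquad(f\colon M'\to M,\quad g\colon UM\to M').
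\end{equation}

A dg algebra $B$ over a field, or the category $\Perf(B)$, is \emph{smooth} if
$B$ is perfect over $B^e=B^\op\otimes B$.
Its \emph{inverse dualizing bimodule} is $\Theta=\hom_{B^e}(B,B^e)$.
If $B$ is also proper, $\Theta$ is inverse to the Serre functor~\cite{Shklyarov}.
The next lemma is a form of \cite[Lemma~4.1]{Keller}.

\begin{lemma}\label{duality}
Let $B$ be smooth over~$\QQ$, and let $\gamma\in\HH_0(B,\Theta)=\Hom_{B^e}(B,B)$
correspond to the identity.
For every nonzero morphism $\phi\colon M\to M'$ of $k$-finite modules,
there is $\psi\colon\Theta M'\to M$ with $\tr_\gamma(\psi\circ\Theta\phi)\neq0$.
\end{lemma}

\begin{proof}
View $\phi$ as a bimodule map from $B$ to $H=\hom_k(M,M')$.
By smoothness, $\hom_{B^e}(B,H)\simeq H\otimes_{B^e}\Theta$,
and this equivalence sends $\phi$ to $(\phi\otimes1)(\gamma)$.
The $k$-dual of the right side is $\hom_{B^e}(\Theta,H^*)$,
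and the supertrace identifies $H^*$ with $\hom_k(M',M)$.
So every functional on $\Hom(M,M')$ has the form
$\phi\mapsto\tr_\gamma(\psi\circ\Theta\phi)$.
\end{proof}

\section{Regularity}\label{s_regular}

We begin locally. Let $(O,\mm)$ be a regular local ring of dimension $n\geq1$.
Let $z_1,\dots,z_m\in O\setminus\mm^2$, units being allowed, and put $h_l=z_1\dotsm z_l$.
Let $\cat{G}$ be the class of finite direct sums of the modules $O/h_l$;
it is closed under summands by the Krull--Schmidt theorem.
Write $N[h]$ for the kernel of $h$ on a module~$N$.

\begin{definition}
A map $N'\to N$ of finitely generated $O/h_m$-modules is a \emph{cover} if
$N'[h_l]\to N[h_l]$ is surjective for every~$l$.
A \emph{syzygy} of $N$ is the kernel of a cover whose source lies in~$\cat{G}$.
\end{definition}

The following is a variant of the calculation made for plane curves in~\cite{BIKR}.

\begin{lemma}\label{syzygy}
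Every $(n-1)$-fold syzygy of a finitely generated $O/h_m$-module $N$ lies in~$\cat{G}$.
\end{lemma}

\begin{proof}
The functor $\Hom(\bigoplus_lO/h_l,-)$, with values in modules over the endomorphism ring,
is fully faithful on $O/h_m$-modules. It identifies $\cat{G}$ with the finitely generated
projectives and covers with surjections.
By Schanuel's lemma, it suffices to treat one sequence of syzygies of~$N$.

We first show that some sequence reaches zero, by induction on $l$ such that $h_lN=0$.
Use only covers by sums of the $O/h_i$ with $i\leq l$.
The functor $N\mapsto N/N[h_{l-1}]$ is exact on the resulting short exact sequences,
and it sends these sums to free modules over $O/z_l$, a ring which is regular local or zero.
After finitely many steps we may thus assume that $N/N[h_{l-1}]$ is free over $O/z_l$.
Lift a basis to a map from a sum of copies of $O/h_l$ to~$N$,
and add a cover of $N[h_{l-1}]$ by the $O/h_i$ with $i<l$.
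This gives a cover of $N$ whose kernel is killed by~$h_{l-1}$.

We obtain a resolution $0\to G_r\to\dots\to G_0\to N\to0$ with $G_i\in\cat{G}$,
spliced from covers. By the snake lemma it remains exact modulo each~$h_l$.
If $h_l$ is not a unit, the $G_i/h_l$ are maximal Cohen--Macaulay over
the Gorenstein ring $O/h_l$ of dimension $n-1$.
So $\Hom(G_\bullet,O/h_l)$ computes $\Ext_{O/h_l}(N/h_l,O/h_l)$,
which vanishes in degrees $\geq n$.
If $r\geq n$, every map from $G_r$ to an object of $\cat{G}$ therefore extends to $G_{r-1}$.
Then $G_r\to G_{r-1}$ splits, and we can shorten the resolution.
\end{proof}

Fix $c\geq1$. Let $A$ be a commutative $O$-algebra with $\pi_0A=O/h_m$
whose homotopy modules lie in $\cat{G}$ and vanish outside the range $[0,c-1]$. Put
\begin{equation}\label{lambda}
P_{j,l}=\tau_{\leq c-1}\Sigma^j(A\otimes_OO/h_l),\quad
P=A\oplus\bigoplus_{j=0}^{c-1}\bigoplus_{l=1}^mP_{j,l},\quad
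\Lambda=\tau_{\geq0}\hom_A(P,P).
\end{equation}
We say that a $\Lambda$-module has \emph{projective dimension $\leq r$} if it is
a finite iterated extension of modules $\Sigma^iL$, where $0\leq i\leq r$ and
$L$ is a summand of a finite sum of copies of~$\Lambda$.

\begin{proposition}\label{gldim}
Every finitely generated discrete $\Lambda$-module has projective dimension $\leq n+c$.
\end{proposition}

\begin{proof}
Let $\cat{H}$ be the category of $A$-modules whose homotopy is finitely generated and
concentrated in $[0,c-1]$, and put $\rho M=\tau_{\geq0}\hom_A(P,M)$.
Call a morphism in $\cat{H}$ a cover if it induces a cover on each~$\pi_i$.
The fiber of a cover lies in~$\cat{H}$. For $M\in\cat{H}$ there are natural exact sequences
\[
0\to(\pi_{j+1}M)/h_l\to\Hom_A(P_{j,l},M)\to(\pi_jM)[h_l]\to0.
\]
They show that every $M$ has a cover by a finite sum of the~$P_{j,l}$.
They also show that a cover induces a surjection on $\pi_0\rho$,
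so that $\rho$ preserves its fiber sequence.

The modules in $\cat{G}$ have projective dimension $\leq1$ over~$O$, so
$A\simeq\bigoplus_i\Sigma^i\pi_iA$ as an $O$-module.
Since the $h_l$ are totally ordered by divisibility,
it follows that all $\pi_iP_{j,l}$ lie in~$\cat{G}$.

We claim that if $M\in\cat{H}$ is $j$-connective and all $\pi_iM$ lie in~$\cat{G}$,
then $\rho M$ has projective dimension $\leq c-1-j$.
Choose a map from a sum of the $P_{j,l}$ to $M$ that is bijective on~$\pi_j$,
and complete it to a cover by adding summands $P_{j',l}$ with $j'>j$.
The cover is split surjective on each~$\pi_i$.
So its fiber is $(j+1)$-connective with homotopy in~$\cat{G}$, and it is zero if $j=c-1$.
The claim follows by descending induction on~$j$.

For arbitrary $M\in\cat{H}$, take the fiber of a cover by a sum of the $P_{j,l}$,
and do this $n-1$ times in all. By Lemma~\ref{syzygy} the result has homotopy in~$\cat{G}$.
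Hence $\rho M$ has projective dimension $\leq(n-1)+(c-1)$.

Finally, let $F$ be a finitely generated discrete $\Lambda$-module.
Choose a $\pi_0$-surjection $\Lambda^a\to F$ with fiber~$F'$
and a $\pi_0$-surjection $\Lambda^b\to F'$ with fiber~$F''$.
Then $F''$ is connective, and $\fib(\Lambda^b\to\Lambda^a)$ is an extension of
$\Sigma^{-1}F$ by~$F''$. Therefore
\[
F''\simeq\tau_{\geq0}\fib(\Lambda^b\to\Lambda^a)
\simeq\rho\bigl(\tau_{\geq0}\fib(P^b\to P^a)\bigr),
\]
which has projective dimension $\leq n+c-2$.
\end{proof}

Now we globalize. Let $Y$ be a smooth proper connected scheme of dimension $n\geq1$
over a field~$k_0$ of characteristic zero.

\begin{definition}\label{adapted}
A commutative algebra $A$ in $\QCoh(Y)$ is \emph{$c$-adapted} if there are divisors
$0=E_0\leq E_1\leq\dots\leq E_m=E$ with each $E_l-E_{l-1}$ smooth, such that
$\pi_0A=\OO_E$, each $\pi_iA$ is locally a finite sum of sheaves~$\OO_{E_l}$,
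and $\pi_iA=0$ for $i\notin[0,c-1]$.
Its \emph{Auslander algebra} $\Lambda$ is defined by~\eqref{lambda},
with $\OO_{E_l}$ in place of $O/h_l$ and $\sHom_A$ in place of $\hom_A$.
\end{definition}

The algebra $\Lambda$ is connective, bounded, coherent, and supported on~$E$,
and its stalks at closed points are of the form~\eqref{lambda}.
The summand $A$ of $P$ gives a summand $\Lambda_A$ of the module~$\Lambda$
with endomorphism algebra~$A$. Hence we have $\QCoh(Y)$-linear functors
\begin{equation}\label{corner}
i=-\otimes_A\Lambda_A\colon\D(A)\to\D(\Lambda),\qquad
q=\sHom_\Lambda(\Lambda_A,-)\colon\D(\Lambda)\to\D(A)
\end{equation}
with $qi\simeq\mathrm{id}$. The functor $q$ is t-exact and preserves coherence.

\begin{theorem}\label{serre}
The category $\Perf(\Lambda)$ is smooth and proper over~$k_0$.
If $S$ is its Serre functor, then $\Sigma^{n+c}S^{-1}$ is given by
a connective $\Lambda$-bimodule.
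\end{theorem}

\begin{proof}
Properness follows from that of~$Y$.
For smoothness, consider a connective algebra $C$ with $\pi_*C$ finite over
a noetherian local ring, and let $\overline{C}$ be $\pi_0C$ modulo its radical.
By Nakayama's lemma and \cite[Proposition~7.2.4.23]{HA},
a module $M$ with $\pi_*M$ finitely generated is perfect as soon as
$M\otimes_C\overline{C}$ is bounded.
At a closed point $y$, the right module $\overline{\Lambda}_y$ is perfect
by Proposition~\ref{gldim}, so by this criterion it is also perfect as a left module.
For closed points $y,y'$, the algebra
$\overline{\Lambda}{}^\op_y\otimes_{k_0}\overline{\Lambda}_{y'}$ is then
semisimple and perfect over $\Lambda^\op\boxtimes\Lambda$ on both sides.
Applying the criterion at the closed points of $Y\times Y$, we see that
the diagonal bimodule is perfect. So $\Perf(\Lambda)$ is smooth.

Serre duality on $Y$ shows that $S$ is given by the bimodule
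$\sHom_Y(\Lambda,\Sigma^n\omega_Y)$. Thus $S^{-1}$ is $\QCoh(Y)$-linear
and is given by the bimodule $S^{-1}\Lambda$.
Suppose that the lowest nonzero homotopy sheaf of $S^{-1}\Lambda$ is in degree~$-j$.
It has a simple quotient $F$ supported at a closed point, and so
\[
0\neq\Hom(S^{-1}\Lambda,\Sigma^{-j}F)\cong\Hom(F,\Sigma^j\Lambda)^*.
\]
Since $\Lambda$ is connective, Proposition~\ref{gldim} gives $j\leq n+c$.
\end{proof}

\section{Connectivity}\label{s_connective}

A connective algebra on a nonaffine scheme need not have connective global sections.
We show that, after multiplication by a nilpotent section,
its Hochschild classes nevertheless come from a connective dg algebra.
In this section, stable categories are $\QQ$-linear and idempotent complete,
and $K$ denotes rationalized nonconnective $K$-theory.

\begin{definition}
Let $T$ be an autoequivalence of a small stable $\infty$-category~$\cat{C}$.
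We write $\cat{C}[T]$ for the category of compact objects among the pairs
$(M,TM\to M)$ with $M\in\Ind\cat{C}$.
\end{definition}

This category is generated by the free pairs $\bigoplus_{w\geq0}T^wC$ with $C\in\cat{C}$.
Their mapping complexes $\bigoplus_{w\geq0}\hom(C,T^wC')$ are graded by the \emph{weight}~$w$.
The weight zero part exhibits $\cat{C}$ as a retract of $\cat{C}[T]$,
and for a localizing invariant $\mathcal{E}$ we denote the complementary summand by
$\widetilde{\mathcal{E}}(\cat{C}[T])$.
As for any nonnegatively graded dg category, the Hochschild complex splits by weight,
compatibly with the circle action, and its weight one part is the induced object
$S^1_+\otimes\HH(\cat{C},T)$. The homotopy fixed points of the latter are
$\Sigma\HH(\cat{C},T)$. So the Chern character and the projection to weight one give maps
\begin{equation}\label{chern}
\widetilde{K}_{N+1}(\cat{C}[T])\to\widetilde{\HC}{}^-_{N+1}(\cat{C}[T])\to\HH_N(\cat{C},T),
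\end{equation}
of which the second is surjective. They are natural in equivariant functors
and in natural transformations $T\to T'$.

We use the following result of~\cite{Goodwillie};
see \cite[Section~3]{LT} for this formulation.

\begin{theorem}[Goodwillie]\label{goodwillie}
The localizing invariant $K^{\inf}=\fib(K\to\HC^-)$ inverts every map of
connective $\QQ$-algebras that is surjective with nilpotent kernel on~$\pi_0$.
\end{theorem}

The next lemma is proven by the argument of Quillen~\cite{Quillen} and
Waldhausen~\cite{Waldhausen} for the vanishing of Nil groups.

\begin{lemma}\label{nil}
If $\cat{C}$ has a bounded t-structure for which $T$ is t-exact,
then $\widetilde{K}_N(\cat{C}[T])=0$ for $N\geq1$.
\end{lemma}

\begin{proof}
Let $\cat{K}$ be the category of quadruples
$(C_0,C_1,u\colon C_0\to C_1,v\colon TC_0\to C_1)$ in~$\cat{C}$.
By additivity, $(C_0,C_1)$ induces $K(\cat{K})\simeq K(\cat{C})^2$.
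Let $\cat{N}$ be the thick subcategory generated by the objects $(C,TC,0,\mathrm{id})$.
Such an object corepresents $\hom(C,\fib u)$, so the right orthogonal of $\cat{N}$ in
$\Ind\cat{K}$ consists of the quadruples with $u$ invertible. These form $\Ind(\cat{C}[T])$.
We get a fiber sequence
\[
K(\cat{N})\to K(\cat{C})^2\to K(\cat{C}[T]),
\]
in which $(0,C)$ is sent to the free pair on~$C$.

The quadruples with $v$ invertible are the pairs $(C,u\colon C\to TC)$,
and they inherit a bounded t-structure from~$\cat{C}$.
Call an object of its heart nilpotent if some iterate $u^j\colon C\to T^jC$ is zero.
The nilpotent objects form a Serre subcategory, and the kernels of the $u^j$ filter
each of them by objects with $u=0$.
So $\cat{N}$ consists of the pairs with nilpotent homotopy objects.
By Barwick's theorem of the heart~\cite{Barwick}, the nonnegative $K$-groups of
$\cat{C}$ and $\cat{N}$ are those of their hearts,
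and these agree by Quillen's d\'evissage theorem~\cite{Quillen}.
In nonnegative degrees the first map above is thus the split injection $(1,T)$.
Hence $K_N(\cat{C})\to K_N(\cat{C}[T])$ is bijective for $N\geq1$.
\end{proof}

For the rest of this section, let $Y$ be a separated noetherian $\QQ$-scheme and
$D$ an effective Cartier divisor with canonical section $s\colon\OO_Y\to\OO_Y(D)$.
Let $\Lambda$ be a connective algebra in $\QCoh(Y)$ such that $\pi_0\Lambda$ is
killed by a power of~$s$, and let $T$ be a connective invertible $\Lambda$-bimodule.
Put $\cat{D}=\Perf(\Lambda)$ and $T'=T(D)$.

\begin{lemma}\label{lift}
For $\gamma\in\HH_N(\cat{D},T)$, the class $s\gamma\in\HH_N(\cat{D},T')$ lies in
the image of $\widetilde{K}_{N+1}(\cat{D}[T'])$.
\end{lemma}

\begin{proof}
We have $\cat{D}[T]=\Perf(\Pi)$ and $\cat{D}[T']=\Perf(\Pi')$,
where $\Pi$ and $\Pi'$ are the tensor algebras of $T$ and $T'$ over~$\Lambda$.
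By Zariski descent, Theorem~\ref{goodwillie} also holds for connective algebras in $\QCoh(Y)$.
So we may compute $\widetilde{K}^{\inf}$ with $\pi_0\Pi$ and $\pi_0\Pi'$.
The map $\pi_0\Pi\to\pi_0\Pi'$ is $s^w$ in weight~$w$, which is zero for large~$w$.
It therefore factors through a graded nilpotent extension of $\pi_0\Lambda$.
Consequently $\widetilde{K}^{\inf}(\cat{D}[T])\to\widetilde{K}^{\inf}(\cat{D}[T'])$ is null.

Lift $\gamma$ to $\widetilde{\HC}{}^-_{N+1}(\cat{D}[T])$ along~\eqref{chern}.
The image of this lift in $\widetilde{\HC}{}^-_{N+1}(\cat{D}[T'])$ has zero boundary in
$\widetilde{K}^{\inf}_N(\cat{D}[T'])$, so it comes from $K$-theory.
\end{proof}

\begin{theorem}\label{connective}
Let $N\geq1$ and $\gamma\in\HH_N(\cat{D},T)$. Then there is $G\in\cat{D}$ such that
$s\gamma$ lies in the image of
\[
\HH_N\bigl(\tau_{\geq0}\hom(G,G),\,\tau_{\geq0}\hom(G,T'G)\bigr)\to\HH_N(\cat{D},T').
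\]
\end{theorem}

\begin{proof}
We present $\cat{D}$ as a quotient of the stable category freely generated by
its underlying additive $\infty$-category, as in~\cite{Klemenc}.
Consider the functors from $\cat{D}^\op$ to spectra that preserve finite sums.
Their category is compactly generated by the $\nu C=\tau_{\geq0}\hom(-,C)$ with $C\in\cat{D}$,
which satisfy $\hom(\nu C,F)\simeq F(C)$. Let $\cat{S}$ be its subcategory of compact objects.

For a cofiber sequence $C'\to C\to C''$ in~$\cat{D}$, the total cofiber of
$\nu C'\to\nu C\to\nu C''$ is the discrete functor
$\operatorname{coker}(\Hom(-,C)\to\Hom(-,C''))$.
Let $\cat{A}\subset\cat{S}$ be the thick subcategory generated by these objects.
Its right orthogonal consists of the exact functors, which form $\Ind\cat{D}$.
So $\cat{A}\to\cat{S}\to\cat{D}$ is a localization sequence, and $\nu C$ is sent to~$C$.
The generators of $\cat{A}$ are exactly the finitely presented functors on
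the homotopy category of~$\cat{D}$. As that category has weak kernels,
they are closed under kernels, cokernels, and extensions~\cite{Freyd}.
Hence $\cat{A}$ consists of the bounded functors with finitely presented homotopy,
and pointwise truncation is a bounded t-structure on it.

The autoequivalence $T'$ acts on the whole sequence, and it is t-exact on~$\cat{A}$.
The sequence $\cat{A}[T']\to\cat{S}[T']\to\cat{D}[T']$ is again a localization sequence:
a pair is right orthogonal to the free pairs on objects of $\cat{A}$ if and only if
its underlying object lies in $\Ind\cat{D}$.
By Lemma~\ref{nil}, the map
$\widetilde{K}_{N+1}(\cat{S}[T'])\to\widetilde{K}_{N+1}(\cat{D}[T'])$ is surjective.
By Lemma~\ref{lift} and the naturality of~\eqref{chern}, the class
$s\gamma$ thus comes from $\HH_N(\cat{S},T')$.
This group is computed by the cyclic bar complex on the generators~$\nu C$.
A cycle involves only finitely many objects~$C$, and we let $G$ be their sum.
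\end{proof}

\section{Nilpotence}\label{s_nilpotent}

We keep $Y$, $D$, $s$, $\Lambda$, $T$, and $\cat{D}$ as in Theorem~\ref{connective}.
A high power of $s$ is a ghost, and the idea of the next proof is
to count $s$ itself as a fraction of a ghost.

\begin{theorem}\label{vanishing}
Suppose that $\cat{D}$ is smooth over $\QQ$ with inverse dualizing bimodule
$\Theta\simeq\Sigma^{-N}T$, where $N\geq1$.
Then there is $G'\in\cat{D}$ with the following property.
If $k\supset\QQ$ is a field and $\phi\colon M\to M'$ is a composite of
$N$ $G'$-ghosts between $k$-finite modules, then $s^2\phi\colon M\to M'(2D)$ is zero.
\end{theorem}

\begin{proof}
Let $\gamma\in\HH_0(\cat{D},\Theta)$ be the class of Lemma~\ref{duality},
and put $U=\Theta(D)$. By Theorem~\ref{connective}, there is $G\in\cat{D}$ such that
$s\gamma$ is the image of a class $\delta\in\HH_0(B_G,U_G)$, where
\[
B_G=\tau_{\geq0}\hom(G,G),\qquad U_G=\tau_{\geq-N}\hom(G,UG).
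\]
As $G$ is compact and vanishes outside~$D$, the map $s^b\colon G\to G(bD)$ is
zero for some $b\geq1$. Put
\[
G_a=\fib(s^a\colon G\to G(aD)),\qquad G'=\bigoplus_{a=0}^b\bigl(G(aD)\oplus G_a\bigr).
\]

\emph{The filtration.}
For a $k$-finite module $M$, consider the $B_G\otimes k$-module $V(M)=\hom(G,M)$.
Let $F^a\pi_iV(M)$ be the submodule of maps that factor through $s^a\colon M(-aD)\to M$.
It is both the image of $\pi_i\hom(G(aD),M)$ and the kernel of the map to $\pi_i\hom(G_a,M)$.
In particular $F^0$ is everything and $F^b=0$. For $i\in\mathbf{Z}$ and $0\leq a\leq b$, define
\[
V^{ib+a}(M)=\fib\bigl(\tau_{\geq i}V(M)\to\Sigma^i(\pi_iV(M)/F^a)\bigr).
\]
This is a functorial tower $\dots\to V^{\alpha+1}(M)\xrightarrow{\iota}V^\alpha(M)\to\cdots$
of $k$-finite $B_G$-modules, equal to $V(M)$ for $\alpha\ll0$ and to zero for $\alpha\gg0$.
It has the following property.
\begin{itemize}
\item[$(*)$] A map from an $i$-connective module to $V(M)$ that sends $\pi_i$ into $F^a$
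lifts to $V^{ib+a}(M)$, uniquely up to contractible choice.
\end{itemize}

\emph{A ghost raises the filtration by~$b$.}
Let $M_1\to M_2$ be a $G'$-ghost with fiber~$M_0$. The sequences
\[
0\to F^a\pi_{i+1}V(M_2)\to F^a\pi_iV(M_0)\to F^a\pi_iV(M_1)\to0
\]
are exact. Indeed, this is clear for $a=0$. In general, surjectivity follows from
the description of $F^a$ as an image and the ghost property for $G(aD)$.
Exactness in the middle follows from the description as a kernel,
because $\pi_{i+1}\hom(G_a,M_2)\to\pi_i\hom(G_a,M_0)$ is injective.
By~$(*)$, the cofiber of $V^\alpha(M_0)\to V^\alpha(M_1)$ is therefore $V^{\alpha+b}(M_2)$,
compatibly with~$\iota$.
So $V(M_1)\to V(M_2)$ lifts to a map of towers $V^\alpha(M_1)\to V^{\alpha+b}(M_2)$.

\emph{The trace.}
Let $\psi$ be any morphism from $\Theta(M'(2D))=(UM')(D)$ to~$M$, and put
\[
\theta\colon UM\xrightarrow{U\phi}UM'\xrightarrow{s}(UM')(D)\xrightarrow{\psi}M.
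\]
Since $\Theta$ is $\QCoh(Y)$-linear, we have
\[
\tr_\gamma(\psi\circ\Theta(s^2\phi))=\tr_{s\gamma}(\theta)=\tr_\delta(\theta_G),
\]
where $\theta_G\colon U_GV(M)\to V(M)$ is induced by~$\theta$.
By Lemma~\ref{duality}, it suffices to show that this number is zero.

The map $\psi s$ sends $F^a\pi_*V(UM')$ into $F^{a+1}\pi_*V(M)$, by the naturality of~$s$.
For $0\leq a<b$, the module $U_GV^{ib+a}(M')$ is $(i-N)$-connective,
and its $\pi_{i-N}$ is generated by the products of $F^a\pi_iV(M')$ with $\pi_{-N}U_G$.
These products map into $F^a\pi_{i-N}V(UM')$.
So, by~$(*)$, the map $\psi s$ induces maps $U_GV^\alpha(M')\to V^{\alpha-Nb+1}(M)$
that commute with~$\iota$.
On the other hand, $\phi$ raises the filtration by~$Nb$. Hence $\theta_G$ lifts to maps
\[
\theta^\alpha\colon U_GV^\alpha(M)\to V^{\alpha+1}(M)
\]
that commute with~$\iota$. By~\eqref{cyclic},
\[
\tr_\delta(\iota\theta^\alpha)=\tr_\delta(\theta^\alpha\circ U_G\iota)
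=\tr_\delta(\iota\theta^{\alpha+1}).
\]
This common value is $\tr_\delta(\theta_G)$ for $\alpha\ll0$ and zero for $\alpha\gg0$.
\end{proof}

We had to work over $\QQ$ in order to apply Goodwillie's theorem.
Over a larger field of definition this increases $N$ by the transcendence degree,
but derivations of the field supply the same number of additional ghosts.

\begin{corollary}\label{factor}
Let $\Lambda$ be the Auslander algebra of a $c$-adapted algebra as in Definition~\ref{adapted},
with $k_0$ finitely generated over~$\QQ$, and let $D=E_{\mathrm{red}}$.
There is $G\in\Perf(\Lambda)$ such that, for every field extension $k/k_0$ and every
$M\in\Coh(\Lambda_k)$, the map $s^2\colon M\to M(2D)$ factors through an object of
$\langle G_k\rangle_{n+c}$.
\end{corollary}

\begin{proof}
Write $\Perf(\Lambda)=\Perf(B)$ for a dg $k_0$-algebra~$B$,
and let $u_1,\dots,u_t$ be a transcendence basis of $k_0$ over~$\QQ$.
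The diagonal $\Delta\colon\Spec k_0\to\Spec(k_0\otimes_\QQ k_0)$ is a regular immersion of
codimension~$t$, so $\Delta^!\simeq\Sigma^{-t}\Delta^*$.
By Theorem~\ref{serre} and adjunction, $B$ is therefore smooth over~$\QQ$, with
inverse dualizing bimodule $\Sigma^{-t}S^{-1}$.
So Theorem~\ref{vanishing} applies with $N=n+c+t$ and yields an object~$G'$.

By Remark~\ref{ghost}, there is a composite $\phi\colon M\to M'$ of $n+c$ $G'_k$-ghosts in
$\Coh(\Lambda_k)$ whose fiber lies in $\langle G'_k\rangle_{n+c}$.
We show that $s^2\phi=0$. Then $s^2\colon M\to M(2D)$ factors through $(\fib\phi)(2D)$,
and we can take $G=G'(2D)$.

Extend the $\partial/\partial u_i$ to commuting derivations of~$k$, and let
$e\colon k\to k[[z]]=k[[z_1,\dots,z_t]]$ be the associated Taylor homomorphism.
The map $k_0\otimes_\QQ k\to k[[z]]$ given by $a\otimes a'\mapsto e(a)a'$ sends
$u_i\otimes1-1\otimes u_i$ to~$z_i$.
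It thus identifies $k[[z]]$ with the completion at the kernel of $k_0\otimes_\QQ k\to k$.
So restriction along $B\otimes_\QQ k\to B_k\otimes_{k,e}k[[z]]$ is fully faithful on
modules whose homotopy is killed by~$(z)$.
It sends the external product $M\boxtimes k$, where $k=k[[z]]/(z)$, to the $k$-finite module~$M$.
Hence
\[
\Ext^*_{B\otimes_\QQ k}(M,M'(2D))\cong
\Ext^*_{B_k}(M,M'(2D))\otimes_k\Ext^*_{k[[z]]}(k,k).
\]
Let $\xi_1,\dots,\xi_t$ be a basis of $\Ext^1_{k[[z]]}(k,k)$; their product is nonzero.
Each $\mathrm{id}\boxtimes\xi_i$ becomes zero over~$B$,
since $\xi_i$ becomes zero after restriction along~$e$. In particular it is a $G'$-ghost.
Theorem~\ref{vanishing} gives $s^2\phi\boxtimes\xi_1\dotsm\xi_t=0$, and so $s^2\phi=0$.
\end{proof}

\section{Optimality}\label{s_optimal}

We produce ghosts from Koszul objects, following \cite{BIKO,Letz25,Mifune}.
The additional step is to do so on a chart of a blowup,
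where $c-1$ more operators are available.

\begin{proposition}\label{lower}
Let $k$ be any field, $1\leq c\leq n$, $Q=k[x_1,\dots,x_n]$, and
$R=Q/(x_1^{2c},\dots,x_c^{2c})$. Then $\dim\Coh(\Spec R)\geq n+c-1$.
\end{proposition}

\begin{proof}
Let $Q'=k[x,y_2,\dots,y_c,x_{c+1},\dots,x_n]$, regarded as a $Q$-algebra by
$x_1=x$ and $x_i=xy_i$ for $2\leq i\leq c$. Let $R'$ be the derived tensor product $R\otimes_QQ'$.

We first claim that $x^{c-1}$ kills every morphism of $\D(R')$ that becomes zero in $\D(R)$.
The algebra $Q'\otimes_QQ'$ is the Koszul algebra over $Q'[y'_2,\dots,y'_c]$ on
generators $\epsilon_i$ with $d\epsilon_i=x(y_i-y'_i)$.
The diagonal $Q'$ is the Koszul algebra on generators $\eta_i$ with $d\eta_i=y_i-y'_i$,
and multiplication is given by $\epsilon_i\mapsto x\eta_i$.
The tensor product over $i$ of the maps $1\mapsto x$, $\eta_i\mapsto\epsilon_i$ is a
$Q'\otimes_QQ'$-linear map $Q'\to Q'\otimes_QQ'$ whose composite with multiplication is $x^{c-1}$.
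So on any $R'$-module $M$, the map $x^{c-1}$ factors through the counit $M\otimes_RR'\to M$.
This proves the claim.

After a change of generators, $R'$ is the Koszul algebra over $Q'$ on $(x^{2c},0,\dots,0)$.
It carries central cohomology operators $\chi_1,\dots,\chi_c$ of degree~$2$.
Since $Q'$ is regular, $\Ext^*_{R'}(M,M')$ is finitely generated over $Q'[\chi_1,\dots,\chi_c]$
for $M,M'\in\Coh(R')$; see \cite{Gulliksen,Pollitz}.
Put $r=n+c-1$, and let $t_1,\dots,t_r$ be the elements
$y_2,\dots,y_c,x_{c+1},\dots,x_n,\chi_1,\dots,\chi_c$.
For $M_0=Q'/(x^c)$, the K\"unneth formula gives
\[
H=\Ext^*_{R'}(M_0,M_0)\cong
H'\otimes_kk[y_2,\dots,y_c,x_{c+1},\dots,x_n,\chi_2,\dots,\chi_c],
\]
where $H'=\Ext^*_{k[x]/(x^{2c})}(k[x]/(x^c),k[x]/(x^c))$.
The periodic resolution shows that $H'$ is $k[x]/(x^c)$ in each degree $\geq0$,
with $\chi_1$ acting as the periodicity.
So $H$ is free over $k[t_1,\dots,t_r]$, and $x^{c-1}\cdot\mathrm{id}$ is part of a basis.

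Let $G\in\Coh(\Spec R)$, so that $G'=G\otimes_QQ'\in\Coh(R')$.
We suppress shifts from the notation.
Given $M_{j-1}$, choose $a_j$ such that $t_j^{a_j}$ kills the $t_j$-power torsion of
$\Ext^*_{R'}(G',M_{j-1})$, and let $M_j$ be the fiber of $t_j^{a_j+1}$ on $M_{j-1}$. Then
\[
M_j\to M_{j-1}\xrightarrow{t_j^{a_j}}M_{j-1}
\]
is a $G'$-ghost, and hence a $G$-ghost in $\D(R)$.
Let $\phi\colon M_r\to M_0$ be the composite of these maps.
By freeness, $\Ext^*_{R'}(M_r,M_0)=H/(t_1^{a_1+1},\dots,t_r^{a_r+1})H$,
and $x^{c-1}\phi$ is the nonzero class of $x^{c-1}t_1^{a_1}\dotsm t_r^{a_r}$.
By the claim, $\phi$ is nonzero in $\D(R)$.
Since $\pi_*M_r$ is finite-dimensional over~$k$, the object $M_r$ lies in $\Coh(\Spec R)$,
and by Remark~\ref{ghost} it does not lie in $\langle G\rangle_r$.
\end{proof}

\section{Proof of Main Theorem}\label{s_main}

It remains to construct the alteration.

\begin{lemma}\label{alteration}
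Let $V$ be a smooth proper connected scheme over a field of characteristic zero and
$\emptyset\neq Z\subsetneq V$ a closed subscheme.
There is a generically finite surjection $f\colon Y\to V$, with $Y$ smooth, proper, and connected,
that has the following properties.
\begin{enumerate}
\item For every $c\geq1$, the algebra $\tau_{\leq c-1}f^*\OO_Z$ is $c$-adapted,
with $E=f^{-1}(Z)$.
\item For $D=E_{\mathrm{red}}$, the composite
$\OO_V\to f_*\OO_Y\xrightarrow{s^2}f_*\OO_Y(2D)$ has a retraction.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite resolution of $\OO_Z$ by vector bundles.
Blow up the ideal of $Z$ and the nonzero ideals of minors of all the differentials.
Over a local domain, a matrix whose ideals of minors are principal can be diagonalized,
and its nonzero diagonal entries generate the quotients of consecutive such ideals.
These quotients define finitely many effective Cartier divisors~$C_1,\dots,C_p$.
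Each homotopy sheaf of the pulled back complex is the torsion part of the cokernel of
a differential, so it is locally a sum of sheaves~$\OO_{C_j}$.
We have $C_j\leq E$ because the homotopy sheaves are $\OO_E$-modules.
After blowing up the $C_i\cap C_j$, the divisors $C_j$ are locally totally ordered.
All of this persists under dominant pullback to an integral scheme.

By resolution of singularities~\cite{Hironaka}, we obtain such a model $Y_0$
that is smooth and on which the preimage of $Z$ has simple normal crossings support.
Cover $Y_0$ by finitely many open sets on which the components of this divisor have equations,
and adjoin cube roots of these equations to the function field.
Let $Y$ be a resolution of the normalization of $Y_0$ in this extension,
chosen so that $E$ has simple normal crossings support.

On~$Y$, the divisors $\min_{|J|=i}\max_{j\in J}C_j$ for $1\leq i\leq p$ form a chain
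between $0$ and~$E$, and locally each $C_j$ is one of them.
Refine this chain to one from $0$ to $E$ with prime differences. This proves~(1).

At the generic point of a component of~$D$, some local coordinate $y$ of $Y_0$
is the cube of a function $w$ vanishing there.
As $dy=3w^2dw$, the Jacobian map $\OO_Y\to\omega_{Y/V}$ factors through $s^2$.
The composite $\OO_V\to f_*\OO_Y\to f_*\omega_{Y/V}\to\OO_V$ with the trace is
multiplication by $\deg f$, as one checks at the generic point. This proves~(2).
\end{proof}

\begin{proof}[Proof of Main Theorem]
We have $1\leq c\leq n$, and in view of Proposition~\ref{lower}
only the upper bound remains.
The pair $X\subset W$ is the base change of a pair $X_0\subset W_0$ with the same properties
over a finitely generated field $k_0\subset k$.
Treating components separately, we may assume that $W_0$ is connected.
By Nagata's and Hironaka's theorems, $W_0$ is open in a smooth proper connected
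$k_0$-scheme~$V$. Let $Z\subset V$ be the schematic closure of~$X_0$.
Take $f\colon Y\to V$ as in Lemma~\ref{alteration},
let $\Lambda$ be the Auslander algebra of $A=\tau_{\leq c-1}f^*\OO_Z$,
and take $G$ as in Corollary~\ref{factor}.

Over~$W_0$, the complex $f^*\OO_Z$ is locally represented by vector bundles in degrees $[0,c]$.
Its $\pi_c$ is a torsion subsheaf of a vector bundle, and so is zero.
Thus $A=f^*\OO_Z$ over~$W_0$.

We now extend scalars to $k$ without changing the notation.
Composing the functor $q$ of~\eqref{corner} with restriction to $f^{-1}(W)$ and
with pushforward from $f^*\OO_X$-modules to $\OO_X$-modules, we obtain an exact functor
\[
\Phi\colon\Coh(\Lambda)\to\Coh(X).
\]
Let $F\in\Coh(X)$, and extend it to $\overline{F}\in\Coh(Z)$. Put
\[
M=\tau_{\leq r}\,i\bigl(f^*\overline{F}\otimes_{f^*\OO_Z}A\bigr)\in\Coh(\Lambda).
\]
Since $W$ is regular, $f^*F$ is bounded.
Since $q$ is t-exact and $qi\simeq\mathrm{id}$, for large $r$ the restriction of $qM$ to
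$f^{-1}(W)$ is~$f^*F$. By the projection formula, $\Phi$ sends $s^2\colon M\to M(2D)$ to the map
\[
F\otimes_{\OO_W}(f_*\OO_Y)|_W\to F\otimes_{\OO_W}(f_*\OO_Y(2D))|_W
\]
in $\Coh(X)$. By Corollary~\ref{factor}, this map factors through an object of
$\langle\Phi G\rangle_{n+c}$. By Lemma~\ref{alteration}(2), the identity of $F$ factors
through this map. Hence $\Coh(X)=\langle\Phi G\rangle_{n+c}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{affine}]
Let $d$ be the asserted bound and $\mm$ a maximal ideal.
If $R_\mm$ is regular, then $\mm$ has a regular affine neighborhood $U$ of dimension
$\dim R_\mm$, and $\dim\Coh(U)\leq\dim R_\mm\leq d$; see for example \cite[Proposition~3.3]{EL}.
Otherwise, write $R$ as a quotient of a polynomial ring,
and choose a maximal set of relations that are linearly independent in the cotangent space at~$\mm$.
Near $\mm$ they define a smooth connected scheme of dimension $n=\edim R_\mm$,
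in which an affine neighborhood $U$ of $\mm$ is closed and nowhere dense.
After shrinking, $c=n-\depth R_\mm$ by the Auslander--Buchsbaum formula.
So Main Theorem gives $\dim\Coh(U)\leq d$.

Cover $\Spec R$ by finitely many such~$U$, and let $G$ be the sum of extensions to $\Spec R$ of
the corresponding generators. Membership in $\langle G\rangle_{d+1}$ can be tested at
maximal ideals by Letz's theorem \cite[Corollary~3.4]{Letz21}, which proves the inequality.
An artinian local $\QQ$-algebra is finite over a coefficient field,
so the last assertion follows from this inequality and Proposition~\ref{lower}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aoki}
K.~Aoki, \emph{Quasiexcellence implies strong generation},
J. Reine Angew. Math. \textbf{780} (2021); arXiv:2009.02013.

\bibitem{Auslander}
M.~Auslander, \emph{Representation dimension of Artin algebras},
Queen Mary College Mathematics Notes, 1971.

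\bibitem{Barwick}
C.~Barwick, \emph{On exact $\infty$-categories and the theorem of the heart},
Compos. Math. \textbf{151} (2015).

\bibitem{BFN}
D.~Ben-Zvi, J.~Francis, D.~Nadler,
\emph{Integral transforms and Drinfeld centers in derived algebraic geometry},
J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{BIKO}
P.~A.~Bergh, S.~B.~Iyengar, H.~Krause, S.~Oppermann,
\emph{Dimensions of triangulated categories via Koszul objects},
Math. Z. \textbf{265} (2010).

\bibitem{BV}
A.~Bondal, M.~Van~den~Bergh,
\emph{Generators and representability of functors in commutative and noncommutative geometry},
Mosc. Math. J. \textbf{3} (2003).

\bibitem{BIKR}
I.~Burban, O.~Iyama, B.~Keller, I.~Reiten,
\emph{Cluster tilting for one-dimensional hypersurface singularities},
Adv. Math. \textbf{217} (2008).

\bibitem{DLM}
T.~De~Deyn, P.~Lank, K.~Manali~Rahul,
\emph{Descending strong generation in algebraic geometry}, arXiv:2502.08629.

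\bibitem{EL}
A.~Elagin, V.~A.~Lunts, \emph{Three notions of dimension for triangulated categories},
J. Algebra \textbf{569} (2021); arXiv:1901.09461.

\bibitem{Freyd}
P.~Freyd, \emph{Representations in abelian categories},
Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.

\bibitem{Goodwillie}
T.~G.~Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology},
Ann. of Math. \textbf{124} (1986).

\bibitem{Gulliksen}
T.~H.~Gulliksen, \emph{A change of ring theorem with applications to Poincar\'e series and
intersection multiplicity}, Math. Scand. \textbf{34} (1974).

\bibitem{Hironaka}
H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of
characteristic zero}, Ann. of Math. \textbf{79} (1964).

\bibitem{Keller}
B.~Keller, \emph{Calabi--Yau triangulated categories},
Trends in Representation Theory of Algebras and Related Topics, Eur. Math. Soc., 2008.

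\bibitem{Klemenc}
J.~Klemenc, \emph{The stable hull of an exact $\infty$-category},
Homology Homotopy Appl. \textbf{24} (2022).

\bibitem{KL}
A.~Kuznetsov, V.~A.~Lunts, \emph{Categorical resolutions of irrational singularities},
Int. Math. Res. Not. (2015).

\bibitem{LT}
M.~Land, G.~Tamme, \emph{On the $K$-theory of pullbacks},
Ann. of Math. \textbf{190} (2019).

\bibitem{LO}
P.~Lank, N.~Olander, \emph{Approximation by perfect complexes detects Rouquier dimension},
Mosc. Math. J. \textbf{25} (2025).

\bibitem{Letz21}
J.~C.~Letz, \emph{Local to global principles for generation time over commutative
noetherian rings}, Homology Homotopy Appl. \textbf{23} (2021); arXiv:1906.06104.

\bibitem{Letz25}
J.~C.~Letz, \emph{The Rouquier dimension of the category of perfect complexes over a
regular ring}, arXiv:2506.24038.

\bibitem{HA}
J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{MMRS}
L.~Ma, P.~M.~McDonald, Rebecca~R.G., K.~Schwede,
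\emph{The Brian\c{c}on--Skoda theorem for pseudo-rational and Du~Bois singularities and
uniformity in excellent rings}, arXiv:2510.11540.

\bibitem{Mifune}
Y.~Mifune, \emph{A lower bound for the Rouquier dimension of derived categories over
commutative rings}, arXiv:2606.31246.

\bibitem{Neeman}
A.~Neeman, \emph{Strong generators in $D^{\mathrm{perf}}(X)$ and $D^b_{\mathrm{coh}}(X)$},
Ann. of Math. \textbf{193} (2021).

\bibitem{Olander}
N.~Olander, \emph{The Rouquier dimension of quasi-affine schemes}, arXiv:2108.12005.

\bibitem{Pollitz}
J.~Pollitz, \emph{Cohomological supports over derived complete intersections and local rings},
Math. Z. \textbf{299} (2021).

\bibitem{Quillen}
D.~Quillen, \emph{Higher algebraic $K$-theory I},
Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem{Rouquier}
R.~Rouquier, \emph{Dimensions of triangulated categories},
J. K-Theory \textbf{1} (2008).

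\bibitem{Shklyarov}
D.~Shklyarov, \emph{On Serre duality for compact homologically smooth DG algebras},
arXiv:math/0702590.

\bibitem{TT}
R.~W.~Thomason, T.~Trobaugh,
\emph{Higher algebraic $K$-theory of schemes and of derived categories},
The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem{Waldhausen}
F.~Waldhausen, \emph{Algebraic $K$-theory of generalized free products},
Ann. of Math. \textbf{108} (1978).

\end{thebibliography}

\end{document}
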